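\documentclass[11pt]{amsart}

\usepackage{amssymb}

\newtheorem{Th}{Theorem}[section] \newtheorem{Cor}[Th]{Corollary}
\newtheorem{Lem}[Th]{Lemma} \newtheorem{Prop}[Th]{Proposition}

\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Nor}{N}
\DeclareMathOperator{\Cen}{C}

\def\Z{\mathbf Z}
\def\Q{\mathbf Q}
\def\C{\mathbf C}
\def\A{\mathbf A}
\def\PP{\mathbf P}
\def\G{\mathbf G}
\def\cO{{\mathcal O}}
\def\fp{{\mathfrak p}}
\def\s{\sigma}
\def\f{\varphi}
\def\e{\varepsilon}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\begin{document}

\begin{abstract}
Settling in characteristic zero a problem raised by Cantat, Regeta and
Xie, we prove that over every field of characteristic zero the affine
space of dimension $n\ge 2$ is determined by its abstract automorphism
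group, and even by one first-order sentence true in that group. Over the
same fields, the function field of a ruled variety of dimension $\ge 2$ is
determined by the group of birational transformations.
\end{abstract}

\title[Recognizing affine spaces and ruled varieties]{On recognizing
affine spaces and ruled varieties from their transformation groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

S.~Cantat, A.~Regeta and J.~Xie proved in \cite{CRX} that a connected
affine variety $X$ over an uncountable algebraically closed field $k$ is
isomorphic to $\A^n_k$ as soon as the abstract groups $\Aut(X)$ and
$\Aut(\A^n_k)$ are isomorphic. They raised the problem of weakening the
hypotheses on $k,$ and showed that the theorem is otherwise optimal
\cite[\S\ 1.1]{CRX}. The same problem arises in birational geometry. Over
uncountable algebraically closed fields of characteristic zero, Regeta,
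Urech and van Santen \cite{RUS} proved that the group $\Bir(X)$ detects
whether $X$ is rational and whether it is {\it ruled}, that is, birational
to a product $Y\times\PP^1.$ Together with Chen and Esser, they went on to
show that a ruled complex variety is determined by $\Bir(X),$ up to
birational maps and automorphisms of $\C$ \cite{CERUS}.

As the authors of \cite{RUS} stress, uncountability is crucial for their
method. A closed subgroup of $\Bir(X)$ has countably many components, so
an uncountable centralizer contains an algebraic family of
transformations. Over $\overline\Q$ or $\Q$ the whole group is countable,
and nothing tells us in advance that it contains any such family. Earlier
characterizations of rationality \cite{Can,CX} use other methods, but they
assume that $\dim X\le n.$

In this paper we dispense with both uncountability and algebraic
closedness in characteristic zero. For every $n\ge2$ we give a first-order
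sentence in the language of groups which, over any field $k$ of
characteristic zero, holds in $\Aut(X)$ exactly when $X\cong\A^n_k$
(Theorem \ref{Affine}). We prove that $\Bir(X)$ determines the function
field of a ruled variety (Theorem \ref{Ruled}). Over algebraically closed
fields, local fields and number fields, rationality in a given dimension
$n\ge2$ is also expressed by one sentence (Corollary \ref{Rational}). The
first-order statements appear to be new even over $\C;$ for their analogue
for homeomorphism groups see \cite{KKN}. The statements on isomorphisms
include the affine and projective lines over all fields of characteristic
zero except number fields. That exception, and countable fields of positive
characteristic, are left open.

The plan is taken from V.~Tolstykh's work \cite{Tol} on automorphism groups
of free nilpotent groups. There, certain involutions called symmetries are
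shown to be definable, products of two symmetries give access to the inner
automorphisms, and the underlying structure is interpreted together with
the action on it. Here products of two symmetries are translations. The
new difficulty is to prove that a subgroup which looks abstractly like a
group of translations really is one (Theorem \ref{Translations}). This
takes up Sections 2 and 3.

Several other ideas are borrowed. The link between the Hodge index theorem,
Ptolemy's inequality and exchange inequalities belongs to the theory of
Lorentzian polynomials and valuated matroids \cite{BHKL,DW}. For the
iterates of one map, uniform polynomial bounds on degrees were recently
obtained by F.~Hu \cite{Hu}, who also uses a Ptolemy inequality. We need a
bound for a group, with an exponent independent of the number of
generators. Lemma \ref{Zero} adapts the zero estimates of Masser and
W\"ustholz \cite{MW}, and Proposition \ref{Bounded} uses the extrapolation
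scheme of transcendence theory. Multiplying a locally nilpotent derivation
by its invariants, as in the last proof, is a standard device in this
subject \cite{Kraft,CRX}.

\section{Bounding the growth exponent}

{\it All ground fields have characteristic zero.} Varieties are
geometrically integral, and $\Bir(X)$ is identified with $\Aut(k(X)/k).$

Let $F=K(t_1,\ldots,t_l)$ be a finitely generated extension of a field $K.$
For $g\in\Aut(F/K)$ let $\|g\|$ be the least $D\ge1$ such that
$g(t_i)=a_i(t)/a_0(t)$ for some polynomials $a_0,\ldots,a_l$ over $K$ of
degree at most $D.$ Substitution shows that $\|gg'\|\le\|g\|\|g'\|,$ and
that a change of generators changes $\|g\|$ by a bounded factor.

Up to Theorem \ref{Translations} we assume that $K$ is algebraically closed
in $F,$ that $F/K$ has transcendence degree $d\ge1,$ and that the $t_i$ are
affine coordinates on a projectively normal model $Y\subseteq\PP^l_K$ of
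$F.$ Let $H$ be the hyperplane class and $H_g$ its pull-back by the
birational map $(g(t_1),\ldots,g(t_l)).$ On every sufficiently high smooth
model, $H_g$ is a big and nef class. The intersection number
$$
[g_1,\ldots,g_d]=(H_{g_1}\cdots H_{g_d})
$$
will be called a {\it bracket}. It is a positive integer, it is symmetric
in its entries, and $[gg_1,\ldots,gg_d]=[g_1,\ldots,g_d].$

\begin{Lem} \label{Compare}
\mbox{\em (a)} $[g_1,\ldots,g_d]\le (H^d)\,\|g_1\|\cdots\|g_d\|.$ This
remains true if the $\|g_i\|$ are computed over an extension of $K.$

\mbox{\em (b)} $\|g\|\le l\,[g,1,\ldots,1].$
\end{Lem}

\begin{proof}
(a) The classes $\|g_i\|H-H_{g_i}$ are effective, the classes $H$ and
$H_{g_i}$ are nef, and intersection numbers do not change under extension
of the ground field.

(b) The polar divisor $Z$ of $g(t_i)$ on $Y$ has degree at most
$[g,1,\ldots,1].$ Let $\pi\colon Y\to\PP^d$ be a finite linear projection.
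The divisor $\pi_*Z$ is given by a form $b$ of degree $\deg Z,$ and
$\pi^*\pi_*Z\ge Z.$ By projective normality, $b\,g(t_i)$ is a form of the
same degree. Now bring the $l$ fractions to a common denominator.
\end{proof}

\begin{Lem} \label{Exchange}
Let $A,B_1,\ldots,B_d$ be big and nef real classes on a smooth projective
variety of dimension $d,$ and let $\Theta$ be a product of $d-1$ such
classes. Then
$$
(A\,\Theta)(B_1\cdots B_d)\le
4^{d-1}\max_j\ (B_j\,\Theta)(A\,B_1\cdots\widehat{B_j}\cdots B_d).
$$
\end{Lem}

\begin{proof}
Let first $\Psi$ be a product of $d-2$ big and nef classes, let
$D_1,\ldots,D_4$ be big and nef, and put $m_{ij}=(D_iD_j\Psi)>0.$ By the
Hodge index theorem the matrix $(m_{ij})$ has at most one positive
eigenvalue. After its diagonal is replaced by zeros it has exactly one, so
its determinant is then at most $0.$ This determinant is
$$
-(a+b+c)(-a+b+c)(a-b+c)(a+b-c),
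$$
where $a,b,c$ are the square roots of $m_{12}m_{34},$ $m_{13}m_{24},$
$m_{14}m_{23}.$ Hence $a\le b+c,$ and
\begin{equation} \label{Ptolemy}
m_{12}m_{34}\le4\max(m_{13}m_{24},\,m_{14}m_{23}).
\end{equation}

The inequality of the Lemma is homogeneous in each $B_j.$ We may therefore
rescale the $B_j$ so that
$(A\,B_1\cdots\widehat{B_j}\cdots B_d)=(B_1\cdots B_d)$ for all $j.$ We
prove the following by induction on $s$: {\it if $\Theta$ is the product of
the $B_i,$ $i\in I,$ and of $s$ further big and nef classes, where
$|I|+s=d-1,$ then}
$$
(A\,\Theta)\le4^s\max_{j\notin I}\,(B_j\,\Theta).
$$
The case $s=0$ is the normalization, and the case $s=d-1$ is the Lemma.

Let $s\ge1$ and write $\Theta=C\Psi,$ with $C$ one of the further classes.
Choose distinct $i,j\notin I$ for which $(B_iB_j\Psi)$ is largest. By the
induction hypothesis for $B_i\Psi$ and $B_j\Psi,$ both $(AB_i\Psi)$ and
$(AB_j\Psi)$ are at most $4^{s-1}(B_iB_j\Psi).$ Applying \eqref{Ptolemy} to
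$A,C,B_i,B_j$ and dividing by $(B_iB_j\Psi),$ we get the claim.
\end{proof}

Let $S$ be a finite symmetric subset of $\Aut(F/K)$ containing $1.$ Write
$M(n)$ for the largest bracket with entries in $S^n.$

\begin{Lem} \label{Scales}
Put $\gamma=3^d.$ For every integer $R\ge d$ there is a constant $C,$
depending only on $d$ and $R,$ such that
$$
\frac{M(\gamma R)}{M(d)}\le C\left(\frac{M(\gamma R)}{M(R)}\right)^{\gamma}.
$$
\end{Lem}

\begin{proof}
Divide all brackets by $M(\gamma R),$ so that those with entries in
$S^{\gamma R}$ are at most $1.$ For $0\le j\le d$ let $\mu_j$ be the
largest bracket with $j$ entries in $S^j$ and the remaining entries in
$S^{3^jR}.$ Thus $\mu_0=M(R)/M(\gamma R)$ and $\mu_d=M(d)/M(\gamma R).$ It
suffices to show that for $j<d$
\begin{equation} \label{Step}
\mu_j^3\le\kappa^{\rho}\mu_{j+1},
\quad\text{where }\kappa=4^{d-1},\ \rho=3^jR.
\end{equation}

Write $\mu_j=[P,g,Q_0],$ where $P$ is a $j$-tuple from $S^j,$ and $g$ and
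the entries of $Q_0$ lie in $S^\rho.$ Choose $1=g_0,g_1,\ldots,g_\rho=g$
with $g_{i+1}\in g_iS.$ Put
$$
\nu_i=\max_Q\,[g_iP,Q],\qquad \e_i=\max_{Q'}\,[g_iP,g,Q'],
$$
where $Q$ and $Q'$ run over the tuples from $S^{2\rho}$ of lengths $d-j$
and $d-j-1.$ All entries here lie in $S^{2\rho}.$ Translating $[P,g,Q_0]$
by $g_i$ we see that $\mu_j\le\nu_i\le1.$ Translating by $g_i^{-1}$ we see
that {\it a bracket with $j+1$ entries in $g_iS^{j+1}$ and the others in
$S^{2\rho}$ is at most $\mu_{j+1}.$} In particular $\e_\rho\le\mu_{j+1}.$

Let $Q'$ realize $\e_i$ and let $Q$ realize $\nu_{i+1}.$ Apply Lemma
\ref{Exchange} with $A=H_g,$ with $\Theta$ given by $(g_iP,Q'),$ and with
$B_1,\ldots,B_d$ given by $(g_{i+1}P,Q).$ If $g$ is exchanged with an entry
of $g_{i+1}P,$ the two factors on the right are at most $\mu_{j+1}$ and
$1.$ If it is exchanged with an entry of $Q,$ they are at most $\nu_i$ and
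$\e_{i+1}.$ So $\e_i\nu_{i+1}\le\kappa\max(\mu_{j+1},\nu_i\e_{i+1}),$ and
$$
\frac{\e_i}{\nu_i}\le\kappa\max\left(\frac{\mu_{j+1}}{\mu_j^2},\,
\frac{\e_{i+1}}{\nu_{i+1}}\right).
$$
Since $\e_\rho/\nu_\rho\le\mu_{j+1}/\mu_j^2,$ descending induction gives
$\e_0/\nu_0\le\kappa^\rho\mu_{j+1}/\mu_j^2.$ Finally $\e_0\ge\mu_j$ and
$\nu_0\le1,$ which proves \eqref{Step}.
\end{proof}

\begin{Prop} \label{Exponent}
There is a number $\alpha>0,$ depending only on $d,$ with the following
property. If $\max\{\|g\|:g\in S^n\}$ is bounded by a polynomial in $n,$
then it is $O(n^\alpha).$
\end{Prop}

\begin{proof}
The function $f(i)=\log M(3^id)$ is non-negative and non-decreasing. By
Lemma \ref{Compare}(a) the number $b=\limsup f(i)/i$ is finite. Put
$p=\gamma d,$ and apply Lemma \ref{Scales} to the set $S^{3^i}$ with
$R=3^pd$:
$$
f(i+p+d)-f(i)\le\log C+\gamma\bigl(f(i+p+d)-f(i+p)\bigr).
$$
Here $C$ depends only on $d.$ Summing over $0\le i<n,$ we obtain
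$$
(p+d)f(n)\le n\log C+\gamma d\,f(n+p+d)+O(1).
$$
Therefore $(p+d)b\le\log C+pb,$ that is, $b\le(\log C)/d.$ It follows that
$M(n)=O(n^\alpha)$ for any $\alpha>(\log C)/(d\log3).$ Now use Lemma
\ref{Compare}(b).
\end{proof}

\section{Recovering translations}

The {\it corank} of a subgroup $W$ of an abelian group $U$ is the dimension
of $(U/W)\otimes\Q.$ Fix an integer $c(d)\ge2d\alpha.$ Let
$\Lambda\le\Aut(F/K)$ be a free abelian group with a given finite basis,
and let $B_n$ be the set of its elements with all coordinates in $[-n,n].$
In the next two statements we assume that
\begin{itemize}
\item $\max\{\|u\|:u\in B_n\}$ is bounded by a polynomial in $n;$
\item every subgroup of $\Lambda$ of corank at most $c(d)$ has fixed field
$K.$
\end{itemize}
Since $B_n=B_1^n,$ Proposition \ref{Exponent} gives a constant $C_0$ such
that $\|u\|\le D(n)=\lceil C_0n^\alpha\rceil$ for $u\in B_n$ and $n\ge1.$

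Let $\Omega$ be an algebraic closure of $F,$ and let $Y_0$ be the affine
part of $Y,$ viewed over $\Omega.$ Write $\cO_E$ for the space of functions
on $Y_0$ given by polynomials of degree at most $E.$ Its dimension
$\chi(E)$ is asymptotic to $(H^d)E^d/d!.$

Consider the point $x=(t_1,\ldots,t_l)\in Y_0(\Omega)$ and its orbit, made
of the points $ux=(u(t_1),\ldots,u(t_l)).$ We have $\f(ux)=u(\f)$ for
$\f\in F.$ So a non-zero function defined over $K$ vanishes nowhere on
$\Lambda x,$ and every element of $\Lambda$ is a local isomorphism at every
point of $\Lambda x.$ Suppose that $\Lambda'\le\Lambda$ has fixed field
$K.$ By Artin's lemma, elements $\f_i\in F$ that are linearly independent
over $K$ give functions $u\mapsto u(\f_i)$ on $\Lambda'$ that are linearly
independent over $\Omega.$ Hence {\it every $\Lambda'$-orbit in $\Lambda x$
is Zariski dense in $Y_0.$}

\begin{Lem} \label{Zero}
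Let $C_1>0.$ If $n$ is large enough and $E\le C_1n^\alpha,$ then no
non-zero function in $\cO_E$ vanishes on $B_nx.$
\end{Lem}

\begin{proof}
Suppose that $P$ is such a function, and put $m=\lfloor n/d\rfloor.$ Call
an irreducible closed subset of $Y_0$ {\it admissible} if it meets
$\Lambda x.$ The group $\Lambda$ acts on the admissible sets by strict
transforms and preserves their dimensions.

For $u\in B_n$ write $u(t_i)=a_i/a_0$ over $K$ in degree at most $D(n),$
and put $P_u=a_0^EP(a_1/a_0,\ldots,a_l/a_0).$ As $a_0$ vanishes nowhere on
$\Lambda x,$ the function $P_u$ vanishes on an admissible set $V$ if and
only if $P$ vanishes on $uV.$ For $0\le j\le d$ let $Z_j$ be the set of
common zeros of the $P_u$ with $u\in B_{jm}.$ By B\'ezout's inequality,
$Z_j$ has at most $(H^d)(ED(n))^d=O(n^{2d\alpha})$ irreducible components.

Let $d_j$ be the largest dimension of an admissible subset of $Z_j.$ Since
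$P\ne0$ and $x\in Z_d,$ we have $d-1\ge d_0\ge\ldots\ge d_d\ge0.$ Thus
$d_j=d_{j+1}$ for some $j<d.$ Take an admissible $V\subseteq Z_{j+1}$ of
this dimension. For $u\in B_m$ the set $uV$ lies in $Z_j.$ A component of
$Z_j$ containing $uV$ is admissible, and so it equals $uV.$ Hence there are
only $O(n^{2d\alpha})$ sets $uV$ with $u\in B_m.$

On the other hand, $V\ne Y_0$ contains an orbit in $\Lambda x$ of the
stabilizer of $V.$ This stabilizer therefore has corank greater than
$c(d),$ and there are at least $(2m+1)^{c(d)+1}$ sets $uV$ with $u\in B_m.$
For large $n$ the two estimates are incompatible.
\end{proof}

\begin{Prop} \label{Bounded}
The numbers $\|u\|,$ $u\in\Lambda,$ are bounded.
\end{Prop}

\begin{proof}
Take $n$ large, and put $D=D(n)$ and $E=4dD.$ Since $(1+1/(4d))^{2d}<2,$ we
have $\chi(E+D)^2<2\chi(E)^2.$ By Lemma \ref{Zero} there is a set
$\Sigma\subseteq B_n$ with $\chi(E+D)$ elements such that no non-zero
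function in $\cO_{E+D}$ vanishes on $\Sigma x.$

Let $\f$ be one of the $t_i.$ Counting unknowns and equations, we find
$P,Q\in\cO_E\otimes\cO_E,$ not both zero, such that
$$
\Delta(u,v)=Q(ux,vx)\,\f(uvx)-P(ux,vx)
$$
vanishes on $\Sigma\times\Sigma.$ We claim that $\Delta$ vanishes on
$\Lambda\times\Lambda.$

For $u\in B_m$ write $u(\f)=a/b$ over $K$ in degree at most $D(m).$ Then
$b(vx)\ne0,$ and $b(vx)\Delta(u,v)$ is the value at $vx$ of the function
$$
Q(ux,\cdot)\,a-P(ux,\cdot)\,b\ \in\ \cO_{E+D(m)}.
$$
As $\Lambda$ is abelian, the same holds with the roles of $u$ and $v$
exchanged. By the choice of $\Sigma,$ it follows that $\Delta$ vanishes on
$\Sigma\times\Lambda,$ and then on $\Lambda\times B_n.$ Suppose that it
vanishes on $\Lambda\times B_m$ for some $m\ge n.$ We have
$E+D(2m)\le C_1m^\alpha$ with $C_1$ independent of $m$ and $n.$ So Lemma
\ref{Zero} shows that $\Delta$ vanishes on $B_{2m}\times\Lambda,$ and then
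on $\Lambda\times B_{4m}.$ The claim follows by induction.

Since $\Lambda x$ is dense, $Q=0$ would imply $P=0.$ So $Q\ne0,$ and
$u(\f)=P(ux,\cdot)/Q(ux,\cdot)$ whenever $Q(ux,\cdot)\ne0.$ Doing this for
every $t_i,$ we obtain a dense open set $O\subseteq Y_0$ such that each $u$
with $ux\in O$ is given over $\Omega$ by polynomials of degree at most
$lE.$ For any $w\in\Lambda$ there is, by density, an element $u$ such that
$ux$ and $uwx$ both lie in $O.$ By Lemma \ref{Compare},
$$
\|w\|\le l\,[w,1,\ldots,1]=l\,[uw,u,\ldots,u]\le l\,(lE)^d(H^d).\qedhere
$$
\end{proof}

We shall use Weil's regularization theorem in the following form
(\cite{Weil}; see also \cite{Can}): {\it a subgroup $\Lambda$ of $\Bir(Y)$
of bounded degree is a Zariski dense subgroup of $\G(K)$ for some algebraic
$K$-group $\G$ acting faithfully on a variety $K$-birational to $Y.$} No
extension of $K$ is needed, because the graphs of the elements of $\Lambda$
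are $K$-points of a Chow variety, so that their closure is defined over
$K.$

The {\it translations} of a purely transcendental extension
$K(x_1,\ldots,x_d)$ of $K$ are the $K$-automorphisms $x_i\mapsto x_i+a_i$
with $a_i\in K.$ Normalizers and centralizers are denoted by $\Nor$ and
$\Cen.$

\begin{Th} \label{Translations}
Let $F/k$ be a finitely generated extension and $U$ a non-trivial
torsion-free abelian subgroup of $\Aut(F/k).$ Suppose that

\mbox{\em (a)} there are $h\in\Nor(U)$ and an integer $q\ge2$ such that
$huh^{-1}=u^q$ for all $u\in U;$

\mbox{\em (b)} no proper $\Nor(U)$-invariant subgroup of $U$ has finite
corank.

\noindent
Then $F$ is a purely transcendental extension $K(x_1,\ldots,x_d)$ of the
fixed field $K=F^U,$ and $U$ consists of translations.
\end{Th}

\begin{proof}
We first find a subgroup to which Proposition \ref{Bounded} applies. For
$\Lambda\le U$ let $K(\Lambda)$ be the algebraic closure of $F^\Lambda$ in
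$F,$ and let $e(\Lambda)$ be the transcendence degree of $F$ over
$K(\Lambda).$ If $\Lambda'\le\Lambda,$ then $e(\Lambda')\le e(\Lambda),$
and equality implies $K(\Lambda')=K(\Lambda).$

Let $d$ be the least integer for which there is a number $c_0$ such that
every finitely generated $\Lambda\le U$ has a subgroup $\Lambda'$ of corank
at most $c_0$ with $e(\Lambda')\le d.$ Call such a subgroup {\it good} in
$\Lambda.$ By the minimality of $d,$ for every $c$ there is a finitely
generated $\Lambda_c\le U$ all of whose subgroups of corank at most $c$
have $e\ge d.$

Fix a good subgroup $\Lambda''$ of $\Lambda_{2c_0}$ and put
$K=K(\Lambda'').$ Let $\Lambda'$ be good in some
$\Lambda\supseteq\Lambda_{2c_0}.$ Then $\Lambda'\cap\Lambda''$ has corank
at most $2c_0$ in $\Lambda_{2c_0},$ so $e(\Lambda'\cap\Lambda'')=d$ and
$$
K(\Lambda')=K(\Lambda'\cap\Lambda'')=K.
$$
Thus $K$ is the common value of $K(\Lambda')$ for the good subgroups of all
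sufficiently large $\Lambda.$ This description shows that $K$ is
$\Nor(U)$-invariant. Each of these $\Lambda'$ acts on $K$ through a finite
group, so the kernel of the action of $U$ on $K$ has corank at most $c_0.$
By (b) this kernel is $U.$ Therefore $K=F^U.$ This field is algebraically
closed in $F,$ the transcendence degree of $F/K$ is $d,$ and $d\ge1$
because $U$ is non-trivial.

Now put $\Lambda=\Lambda_{c(d)}.$ Its subgroups of corank at most $c(d)$
have fixed field $K.$ By (a), the elements of $B_n$ are words of length
$O(\log n)$ in $h$ and the basis of $\Lambda.$ So their degrees over $k,$
and a fortiori over $K,$ are bounded by a polynomial in $n.$ By Proposition
\ref{Bounded} and Weil's theorem, $\Lambda$ is dense in a commutative
algebraic $K$-group $\G$ acting faithfully on a model of $F/K.$ This action
has a dense orbit. Since $\G$ is commutative, that orbit is a $\G$-torsor,
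and so $\G$ is connected of dimension $d.$

A birational map of the torsor that commutes with $\Lambda$ commutes with
$\G,$ and hence belongs to $\G.$ Thus $U\le\G(K).$ Moreover $\G$ depends
only on $U.$ Indeed, a $U$-equivariant birational map between two such
torsors is everywhere defined, as $U$ is dense, and it identifies the two
groups, each being the centralizer of $U.$ Consequently $\Nor(U)$ acts on
$\G$ by automorphisms that are semilinear with respect to its action on
$K.$

Let $\G_u$ be the largest unipotent subgroup of $\G.$ The quotient
$\G'=\G/\G_u$ is an extension of an abelian variety by a torus. We claim
that every $u\in U$ has finite order in $\G'.$ Write $K=k(s_1,\ldots,s_r).$
Choose a finitely generated subfield $k_1$ of $k$ such that
$K_1=k_1(s_1,\ldots,s_r)$ is $h$-invariant and such that $\G',$ its
abelian quotient, the image of $u$ and the action of $h^{\pm1}$ are defined
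over $K_1.$ For $u\ne1$ the elements $h^{-j}uh^j$ generate a copy of
$\Z[1/q],$ which maps to $\G'(K_1).$ The $K_1$-points of the abelian
quotient form a finitely generated group, by the Mordell--Weil--N\'eron
theorem \cite{Lang}. So a subgroup of finite index, again isomorphic to
$\Z[1/q],$ maps to the torus. The torus splits over a finitely generated
field, and the multiplicative group of such a field is free abelian modulo
torsion. Since $\Z[1/q]$ has no non-zero homomorphism to a free abelian
group, the claim follows.

Thus $U\cap\G_u$ is an $\Nor(U)$-invariant subgroup of corank $0.$ By (b)
it is $U,$ and by density $\G=\G_u.$ In characteristic zero this means that
$\G\cong\G_a^d,$ and every torsor under this group is trivial.
\end{proof}

\section{Interpretations}

Let $F$ be the function field of a variety over $k,$ and let
$G=\Aut(F/k).$

\begin{Lem} \label{Normalizer}
Suppose that $F=K(x_1,\ldots,x_d)$ is purely transcendental over a field
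$K\supseteq k,$ with $d\ge1.$ Let $T\cong K^d$ be the group of translations
and $u_1,\ldots,u_d$ its standard basis.

\mbox{\em (a)} $\Cen(u_1,\ldots,u_d)=T\rtimes\Aut(K/k)$ and $\Cen(T)=T.$

\mbox{\em (b)} $\Nor(T)=T\rtimes(\GL_d(K)\rtimes\Aut(K/k)).$

\mbox{\em (c)} An element of $\Nor(T)/T$ commutes with all its conjugates
if and only if it is a scalar.
\end{Lem}

\begin{proof}
(a) The fixed field of $u_1,\ldots,u_d$ is $K.$ So an element $g$ of their
centralizer preserves $K,$ and $g(x_i)-x_i\in K.$ Such an element
centralizes $T$ only if it is trivial on $K.$

(b) Let $g\in\Nor(T).$ Then $g$ preserves $K,$ and the elements
$a_{ij}=u_jg(x_i)-g(x_i)$ lie in $K.$ Hence $g(x_i)-\sum_ja_{ij}x_j$ is
fixed by all $u_j,$ and lies in $K$ too.

(c) The scalars form an abelian normal subgroup. Conversely, let $g$
commute with its conjugates, and let it act on $K$ by $\theta.$ Then $g$
commutes with its commutator with any scalar, so $\theta$ fixes
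$\theta(a)/a$ for all $a\ne0.$ Suppose that $\theta(a)\ne a,$ and put
$b=\theta(a)/a,$ $b'=\theta(a+1)/(a+1).$ Then $(b-b')a=b'-1\ne0,$ so
$\theta$ fixes $a,$ which is absurd. Thus $g\in\GL_d(K),$ and abelian
normal subgroups of this group are central.
\end{proof}

A {\it ruling} of $F$ is a presentation $F=K(x)$ with $k\subseteq K$ and
$x$ transcendental over $K.$ Its {\it pair of symmetries} consists of the
$K$-automorphisms $\s\colon x\mapsto-x$ and $\s'\colon x\mapsto1-x.$

Now let $\s,\s'$ be involutions in an arbitrary group. Put $u=\s\s'$ and
$$
U=\{\s\cdot c\s c^{-1}:c\in\Cen(u)\}.
$$
When $U$ is an abelian subgroup, let $\Gamma$ be the group of automorphisms
of $U$ induced by $\Nor(U).$ The set $U$ is definable from $\s$ and $\s',$
and $\Gamma$ is interpretable together with its action on $U.$ So the
following are first-order conditions on the pair $(\s,\s').$
\begin{itemize}
\item[(R1)] $U=\Cen(U)$ and $1\ne u\in U.$
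\item[(R2)] The elements of $\Gamma$ commuting with all their conjugates
form, together with zero, a subfield $L$ of $\End(U),$ and $\dim_LU=1.$
\end{itemize}

\begin{Prop} \label{Pairs}
The pair of symmetries of a ruling $F=K(x)$ satisfies {\em (R1)} and
{\em (R2)}, with $L=K.$ Conversely, suppose that a pair of involutions of
$G$ satisfies {\em (R1)} and {\em (R2)}, and that $L$ has characteristic
zero and is not a number field. Then it is the pair of symmetries of a
ruling.
\end{Prop}

\begin{proof}
For a ruling we have $u(x)=x+1.$ By Lemma \ref{Normalizer}(a) the elements
$c\s c^{-1}$ are the symmetries $x\mapsto a-x$ with $a\in K.$ So $U$ is the
group of translations, and the first statement follows from the same Lemma.

In the converse, $U$ is a vector space of infinite dimension over $\Q,$ and
$L^*$ is transitive on its non-zero elements. Hence Theorem
\ref{Translations} applies, with $h$ inducing $2\in L.$ So $U$ lies in the
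group $T$ of translations of some presentation $F=K(x_1,\ldots,x_d).$ By
(R1), $U=T.$ By Lemma \ref{Normalizer}(c), $L=K,$ and so $d=1.$

The involution $\s$ inverts every element of $U,$ since each of them is a
product of $\s$ and an involution. By Lemma \ref{Normalizer}(b), $\s$ is
trivial on $K$ and $\s(x_1)=a-x_1$ with $a\in K.$ A suitable multiple $x$
of $x_1-a/2$ satisfies $\s(x)=-x$ and $u(x)=x+1,$ and then $\s'(x)=1-x.$
\end{proof}

\begin{Th} \label{Ruled}
Let $X$ be a variety over $k$ and $Y$ a variety over $k',$ where $k'(Y)$ is
not a number field. If the groups $\Bir(X)$ and $\Bir(Y\times\PP^1)$ are
isomorphic, then $X$ is ruled and the fields $k(X)$ and $k'(Y\times\PP^1)$
are isomorphic.
\end{Th}

\begin{proof}
Carry the pair of symmetries of the ruling $k'(Y)(x)$ to $\Bir(X)$ and
apply Proposition \ref{Pairs}.
\end{proof}

If $k$ and $k'$ are algebraically closed, they are the largest
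algebraically closed subfields of the two function fields. In that case $X$
is birational to $Y\times\PP^1$ up to an isomorphism of the ground fields.

\begin{Lem} \label{Commuting}
Let $F=K_i(x_i),$ $1\le i\le n,$ be rulings with pairs of symmetries
$(\s_i,\s_i'),$ and put $u_i=\s_i\s_i'.$ Suppose that members of different
pairs commute. Then $F=K(x_1,\ldots,x_n)$ is purely transcendental over the
field $K$ of elements of $K_1$ fixed by $u_2,\ldots,u_n,$ and the $u_i$
form the standard basis of the translations.
\end{Lem}

\begin{proof}
The only $y\in F$ with $u_i(y)=y+1$ and $\s_i(y)=-y$ is $x_i.$ So for
$j\ne i$ the automorphism $u_j$ fixes $x_i.$ It also preserves $K_i,$ the
fixed field of $u_i.$ Thus $u_1,\ldots,u_{i-1}$ act on $K_i(x_i)$ through
the coefficients. Computing their fixed field, we get
$$
K_1\cap\ldots\cap K_{i-1}=(K_1\cap\ldots\cap K_i)(x_i),
$$
and the Lemma follows by induction on $i.$
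\end{proof}

To obtain single sentences we need a first-order substitute for the
assumptions on $L$ in Proposition \ref{Pairs}. The group $\Gamma$ acts on
the field $L$ by conjugation. If $\tau\in\Gamma$ and $t\in L$ satisfy
$\tau(t)=t+1,$ put
$$
Z(\tau,t)=\Bigl\{c\in L:\tau(c)=c\text{ and }
\frac1t-\frac1{t+c}=\tau(y)-y\text{ for some }y\in L\Bigr\}.
$$
This set contains $0.$ Our last condition is the following.
\begin{itemize}
\item[(R3)] There are $\tau$ and $t$ as above such that $Z(\tau,t)$ is
closed under $c\mapsto c+1$ and contains no $a,b$ with $1+a^2+b^2=0.$
\end{itemize}
Since $1+a^2+b^2=0$ is solvable in every finite prime field, (R3) forces
$L$ to have characteristic zero. Then $t$ has an infinite orbit under
$\tau,$ so $L$ is not a number field.

If $L=K'(t)$ has characteristic zero and $\tau$ is trivial on $K',$ then
$Z(\tau,t)=\Z,$ and (R3) holds. Indeed, for $c\in\Z$ a telescoping sum
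provides $y.$ For $c\notin\Z$ we use the residue test of rational
summation: the residues of $1/t-1/(t+c)$ at the integers add up to $1,$
while those of $\tau(y)-y$ add up to $0.$

\begin{Th} \label{Sentence}
Let $n\ge2,$ and let $\psi$ be a sentence in the language of fields with an
extra unary predicate. One can construct a sentence $\beta_{n,\psi}$ in the
language of groups such that, for every field $k$ of characteristic zero
and every variety $X$ over $k,$ the following are equivalent:

\mbox{\em (a)} $\beta_{n,\psi}$ holds in $\Bir(X);$

\mbox{\em (b)} $k(X)$ is purely transcendental of degree $n$ over a field
$K\supseteq k$ such that $\psi$ holds in $(K,\Z).$
\end{Th}

\begin{proof}
The sentence asserts the existence of $n$ pairs of involutions satisfying
(R1)--(R3), and of an element $t$ of the field $L_1$ of the first pair,
such that:
\begin{itemize}
\item members of different pairs commute, and $u_2(t)=t+1;$
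\item $\psi$ holds in the subfield of $L_1$ fixed by $u_2,\ldots,u_n,$ with
the predicate $Z(u_2,t).$
\end{itemize}
If (b) holds, the $n$ coordinate rulings and $t=x_2$ are witnesses.
Conversely, by Proposition \ref{Pairs} and Lemma \ref{Commuting}, any
witnesses come from a presentation $k(X)=K(x_1,\ldots,x_n),$ with
$L_1=K(x_2,\ldots,x_n).$ The element $t-x_2$ is fixed by $u_2.$ So
$Z(u_2,t)=\Z,$ and $\psi$ is evaluated in $(K,\Z).$
\end{proof}

\begin{Cor} \label{Rational}
\mbox{\em (a)} Let $n\ge2,$ and let $k$ be a number field or a field with
finitely many square classes, for instance an algebraically closed or a
local field. There is a sentence which, for varieties $X$ over $k,$ holds
in $\Bir(X)$ if and only if $X$ is $k$-birational to $\PP^n.$

\mbox{\em (b)} Let $k$ be algebraically closed or of finite transcendence
degree over $\Q.$ Let $n\ge1,$ with $n\ge2$ if $k$ is a number field. If
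$X$ is a variety over $k$ and $\Bir(X)\cong\Bir(\PP^n_k),$ then $X$ is
$k$-birational to $\PP^n.$
\end{Cor}

\begin{proof}
A field $K$ with $k\subsetneq K\subseteq k(X)$ is finitely generated and
transcendental over $k.$ It has infinitely many independent discrete
valuations, and so infinitely many square classes.

For (a), let $\psi$ bound the degree over the field of fractions of $\Z,$
or the number of square classes, by its value for $k.$ For (b), carry the
$n$ coordinate pairs of symmetries to $\Bir(X).$ By Proposition \ref{Pairs}
and Lemma \ref{Commuting}, $k(X)=K(x_1,\ldots,x_n)$ with $K$ abstractly
isomorphic to $k.$ The hypothesis on $k$ then forces $K=k.$
\end{proof}

Some hypothesis on $k$ is necessary here. Let $C$ be a curve over $\Q$ of
genus at least $3$ with no non-trivial geometric automorphisms, and let $k$
be the union of the function fields of $C,C^2,C^3,\ldots$ Then
$k(C)\cong k,$ and $\Bir(C_k\times\PP^n)=\Bir(\PP^n_{k(C)})$ is isomorphic
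to $\Bir(\PP^n_k).$

\begin{Cor}
Let $Y$ be a variety over $k'.$ The group $\Bir(Y\times\PP^2)$ has an
unstable and undecidable theory. If $k$ and $k'$ are finitely generated
over $\Q,$ and $X$ is a variety over $k$ with $\Bir(X)$ elementarily
equivalent to $\Bir(Y\times\PP^2),$ then $k(X)\cong k'(Y\times\PP^2).$
\end{Cor}

\begin{proof}
The proof of Theorem \ref{Sentence} interprets the ring $\Z,$ with
parameters from a definable set. By \cite{DP}, a finitely generated field
of characteristic zero is characterized among all finitely generated fields
by one sentence. Take for $\psi$ the sentence that characterizes $k'(Y).$
\end{proof}

We turn to affine spaces. With $u,U,\Gamma$ attached to a pair of
involutions as before, consider the following first-order conditions.
\begin{itemize}
\item[(A1)] $U$ is an abelian subgroup, $1\ne u\in U,$ and the centre of
$\Gamma$ forms, together with zero, a subfield $L$ of $\End(U).$
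\item[(A2)] For some $\delta\in\Gamma$ the set of eigenvalues of $\delta$
in $L$ contains $1,$ is closed under doubling, and contains no $c$ with
$2c=1.$
\item[(A3)] Some $\tau\in\Gamma\setminus\{1\}$ fixes $u,$ is conjugate to
$\tau^2,$ and is such that $\tau'-1$ maps $U$ onto $U$ for every
$\tau'\ne1$ in the double centralizer of $\tau$ in $\Gamma.$
\item[(A4)] There are $n$ elements whose centralizer $V$ is abelian and
contains both them and $u.$ All non-trivial elements of $V$ are conjugate.
The largest elementary abelian $2$-subgroups of $\Nor(V)/V$ have order
$2^n.$
\end{itemize}
Note that $\Cen(V)=V$ in (A4). Let $\alpha_n$ be the sentence saying that
some pair of involutions satisfies (A1)--(A4).

\begin{Lem} \label{Model}
For $n\ge2$ the sentence $\alpha_n$ holds in $\Aut(\A^n_k).$
\end{Lem}

\begin{proof}
Put $R=k[x_2,\ldots,x_n],$ and take the $R$-automorphisms $x_1\mapsto-x_1$
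and $x_1\mapsto1-x_1$ of $R[x_1].$ As in Lemma \ref{Normalizer}, $U$ is the
group of translations of $x_1$ by elements of $R,$ and
$\Gamma=k^*\times\Aut(R/k)$ acts naturally on $U\cong R.$ An automorphism
of $R$ that commutes with all translations by constants is such a
translation. No non-trivial translation commutes with $-\operatorname{id},$
so the centre of $\Gamma$ is $k^*$ and $L=k.$

For (A2) take $\delta\colon x_2\mapsto2x_2,$ whose eigenvalues are
$1,2,4,\ldots$ For (A3) take $\tau\colon x_2\mapsto x_2+1.$ An element of
its double centralizer has the form $a\tau_1,$ where $a\in k^*$ and
$\tau_1$ is a translation. If $a\ne1,$ then $a\tau_1-1$ is bijective, since
$\tau_1-1$ is locally nilpotent. If $a=1$ and $\tau_1\ne1,$ it is a
difference operator, which is surjective on $R.$ For (A4) take the $n$ unit
translations; then $V=k^n$ and $\Nor(V)/V=\GL_n(k).$
\end{proof}

Our last theorem answers the question of \cite{CRX} in characteristic zero.
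As in that paper, $X$ may be reducible and its dimension is arbitrary.

\begin{Th} \label{Affine}
Let $k$ be any field of characteristic zero, and let $X$ be a reduced,
geometrically connected affine scheme of finite type over $k.$

\mbox{\em (a)} For $n\ge2$ the sentence $\alpha_n$ holds in $\Aut(X)$ if
and only if $X\cong\A^n_k.$

\mbox{\em (b)} Let $n\ge1,$ with $n\ge2$ if $k$ is a number field. If the
abstract groups $\Aut(X)$ and $\Aut(\A^n_k)$ are isomorphic, then
$X\cong\A^n_k.$
\end{Th}

\begin{proof}
(a) In view of Lemma \ref{Model}, suppose that (A1)--(A4) hold in
$\Aut(X),$ and put $A=k[X].$ By (A2) the field $L$ has characteristic zero:
in characteristic $2$ the automorphism $\delta$ would have the eigenvalue
$0,$ and in odd characteristic $1/2$ is a power of $2.$ So $U$ is a vector
space over $\Q.$ In additive notation, (A3) gives $w\in U$ with
$\tau w=w+u.$ Hence $\tau$ has infinite order, and $\tau^j-1$ is surjective
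for all $j\ge1.$

Let $N_0$ be the subgroup of $\Nor(U)$ that fixes every minimal prime of
$A.$ It is normal of finite index, say $r,$ and it contains the divisible
group $U.$ We claim that
\begin{itemize}
\item[$(*)$] every $N_0$-invariant subgroup $W$ of $U$ is a $\Q$-subspace,
and $W=U$ if $W$ has finite codimension.
\end{itemize}
Indeed, $W$ is stable under the scalars $m^{-r}$ for all integers $m\ge1,$
so it is a subspace. If it has finite codimension, so does the intersection
$W'$ of its finitely many images under $\Gamma.$ The eigenvalues of $\tau$
on $U/W'$ are roots of unity, because $\tau$ is conjugate to $\tau^2.$ As
all $\tau^j-1$ are surjective, $U/W'=0.$

Next we show that $u-1$ is locally nilpotent on $A.$ Since $A$ is reduced,
it suffices to consider $A/\fp$ for a minimal prime $\fp,$ and we may
assume that $U$ acts on it non-trivially. By $(*),$ the image of $U$
satisfies the hypotheses of Theorem \ref{Translations}, with $q=2^r.$ So
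the field of fractions of $A/\fp$ is $K(x_1,\ldots,x_d),$ and $U$ acts by
translations with fixed field $K.$ Up to scalars, only finitely many
irreducible polynomials divide the denominators of elements of the finitely
generated algebra $A/\fp.$ The divisible group $U$ permutes them, and so
fixes each of them up to a scalar. The scalar is $1,$ since translations
preserve leading forms. Such a polynomial would lie in $K,$ so there is
none. Thus $A/\fp\subseteq K[x_1,\ldots,x_d],$ where $u-1$ is locally
nilpotent.

By (A4), every $v\in V$ is now the exponential of a locally nilpotent
derivation $\partial_v=\log v$ of $A.$ These derivations commute and
preserve the minimal primes. Fix a minimal prime $\fp$ such that
$\partial=\partial_u$ is non-zero on $A/\fp.$

We claim that {\it every $V$-invariant $f\in A\setminus\fp$ is a unit
modulo $\fp.$} The automorphism $\exp(f\partial)$ is non-trivial and
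centralizes $V,$ so it lies in $V.$ By (A4), $f\partial=g\partial g^{-1}$
for some automorphism $g.$ If $I$ is the ideal generated by $\partial(A),$
then $g(I)=fI\subseteq I.$ The ascending chain of ideals $g^{-j}(I)$
stabilizes, whence $fI=I.$ The image of $I$ in the Noetherian domain
$A/\fp$ is non-zero, and the claim follows from Nakayama's lemma.

Choose $v_1,\ldots,v_e\in V$ whose derivations form a basis of the span of
all $\partial_v$ over the field of fractions of $A/\fp.$ An element of
$A/\fp$ fixed by the $v_i$ is then fixed by $V.$ We shall use twice that
finitely many commuting locally nilpotent operators on a non-zero space
have a non-zero common kernel.

Suppose that $A$ has other minimal primes, and let $J$ be their
intersection. The ideal $J$ is non-zero, is $V$-invariant and embeds in
$A/\fp.$ So it contains a non-zero $V$-invariant element. By the claim,
$J+\fp=A,$ which contradicts connectedness. Thus $\fp=0,$ and by the claim
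the ring $A^V$ is a field. It embeds in a residue field of $A,$ so it is
finite over $k.$ As $X$ is geometrically connected, $A^V=k.$

The derivations $\partial_{v_i}$ define an action of $\G_a^e$ on $X.$ It is
faithful, since they are linearly independent, and its only invariants in
$A\otimes\bar k$ are the constants. Every non-zero invariant ideal of
$A\otimes\bar k$ contains a non-zero invariant, and so is the unit ideal.
Applying this to the ideal of a closed orbit, we see that the action is
transitive over $\bar k.$ Therefore $X$ is a $\G_a^e$-torsor. Hence
$X\cong\A^e_k,$ with the $v_i$ as unit translations.

The centralizer of the $v_i$ is the group of all translations. It contains
$V,$ and so it equals $V,$ because $\Cen(V)=V.$ Thus
$\Nor(V)/V=\GL_e(k),$ whose largest elementary abelian $2$-subgroups have
order $2^e.$ By (A4), $e=n.$

(b) For $n\ge2$ this follows from (a). For $n=1$ let $U=V$ be the subgroup
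of $\Aut(X)$ that corresponds to the translations of the line. Then (A4)
holds, and $\Gamma=k^*$ is transitive on the non-zero elements of the
infinite-dimensional $\Q$-space $U.$ So in the proof of $(*)$ we get $W'=U$
at once, and the rest of the argument is unchanged.
\end{proof}

\end{document}
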